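\documentclass[12pt]{amsart}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem*{thmA}{Theorem (I)}
\newtheorem*{thmB}{Theorem (II)}
\newtheorem*{thmC}{Theorem (III)}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tv}{\tilde v}
\DeclareMathOperator{\diverg}{div}
\DeclareMathOperator{\curl}{curl}

\title[Finite energy of steady flows past an obstacle]{Finite energy of steady Navier--Stokes flows\\ past an obstacle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider steady Navier--Stokes flows in exterior domains with nonzero velocity at infinity, without assuming that the Dirichlet integral is finite. In the plane, we prove that every such flow has finite Dirichlet integral and is physically reasonable in the sense of Finn and Smith. No rate of convergence is needed, and it even suffices that the flow be bounded and uniformly free of backflow near infinity.

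Consequently, at small Reynolds number the Finn--Smith flow is the only solution of the plane obstacle problem. This removes the energy hypothesis from the uniqueness theorem of Korobkov and Ren.

In three dimensions, we obtain the corresponding results, and a Liouville theorem, whenever the limit is attained at a rate $|x|^{-a}$ with $a>1/6$. Finn's classical theorem requires $a>1/2$, where $1/2$ is the scale-invariant exponent.

The proofs adapt a scheme of anisotropic barriers, decay bootstrapping and flux identities that Gama, Mart\'in and M{\o}ller developed for translating solitons.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A steady viscous flow past an obstacle in $\R^n$, $n=2,3$, is a smooth solution of
\begin{equation}\label{NS}
-\Delta u+(u\cdot\nabla)u+\nabla p=0,\qquad \diverg u=0,
\end{equation}
on the closure of an exterior domain $\Omega$, such that
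\begin{equation}\label{BC}
u|_{\partial\Omega}=0,\qquad u(x)\to u_\infty\neq0\quad\text{as }|x|\to\infty.
\end{equation}
Although \eqref{BC} asks only for a limit, the theory of this problem has been built inside two classes of solutions that require more. The first consists of the \emph{$D$-solutions}, which go back to Leray \cite{Leray} and have finite Dirichlet integral $\int|\nabla u|^2$ near infinity. The second consists of the \emph{physically reasonable} solutions of Finn \cite{Finn59,Finn65} and Smith \cite{Smith}, for which
\begin{equation}\label{rate}
u(x)-u_\infty=O(|x|^{-a})
\end{equation}
with some $a>1/2$ if $n=3$, and some $a>1/4$ if $n=2$. Solutions in the second class have a paraboloidal wake, described to leading order by Oseen's fundamental solution.

The relation between the two classes is well understood. Babenko \cite{Babenko} proved that three-dimensional $D$-solutions are physically reasonable. In the plane, after work of Gilbarg--Weinberger \cite{GW} and Amick \cite{Amick88,Amick91}, Sazonov \cite{Sazonov} proved the same for $D$-solutions with a nonzero uniform limit, and Korobkov--Pileckas--Russo \cite{KPR} showed that every $D$-solution has a uniform limit. Korobkov--Ren \cite{KR} then proved that the flow constructed by Finn--Smith \cite{FS} for small $|u_\infty|$ is unique among $D$-solutions. See \cite{Finn73,Galdi} for surveys, \cite{KR2,KZ} for later developments in the finite energy setting, and \cite{KTW} for plane flows with $\nabla u\in L^s$, $2<s<\infty$.

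This leaves a basic question: \emph{does every solution of \eqref{NS}--\eqref{BC} belong to these classes?} A solution outside them would have infinite Dirichlet integral and would approach $u_\infty$ too slowly for linearization to apply. To our knowledge such solutions have not been excluded in either dimension, even at small Reynolds number. Our first result settles the question in the plane.

\begin{thmA}
Let $(u,p)$ be a smooth solution of \eqref{NS} outside a disk in $\R^2$. Suppose that $u$ is bounded and that $u\cdot\ee\geq c>0$ near infinity, for some unit vector $\ee$. Then $u$ is a $D$-solution, and there is $u_\infty\neq0$ such that
\[
u(x)=u_\infty+O(|x|^{-1/2}).
\]
In particular, every plane solution that tends to a nonzero limit is physically reasonable.
\end{thmA}

\begin{rem}
No boundary condition, flux condition, symmetry or smallness is assumed. Neither of the two hypotheses can be dropped. The shear flow $u=(1+x_2^2,0)$, $p=2x_1$, satisfies $u_1\geq1$ but is not a $D$-solution. Hamel's spiral flow $u=-r^{-1}\ee_r+\ee_\theta$ \cite{Hamel} is bounded near infinity and has $|u|\geq1$, but its vorticity $1/r$ is not square integrable.
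\end{rem}

In three dimensions the vorticity no longer obeys a maximum principle. Note that $u(x+tu_\infty)-u_\infty$ solves the time-dependent Navier--Stokes equations, and that \eqref{rate} amounts to decay like $|t|^{-a}$. Thus Finn's exponent $1/2$ is the scale-invariant one, and below it the nonlinear term is not a perturbation. Our second result goes well below this exponent.

\begin{thmB}
Let $(u,p)$ be a smooth solution of \eqref{NS} outside a ball in $\R^3$. Suppose that \eqref{rate} holds with $u_\infty\neq0$ and some $a>1/6$. Then $u$ is a $D$-solution, and
\[
u(x)=u_\infty+O(|x|^{-1}).
\]
If $(u,p)$ is a smooth solution on all of $\R^3$, then $u\equiv u_\infty$.
\end{thmB}

We do not claim that $1/6$ is optimal. In three dimensions the question remains open for slower convergence.

The new content of Theorems (I) and (II) is the finiteness of the Dirichlet integral, proved in Theorems \ref{thm:plane} and \ref{thm:space}. The pointwise rates then follow from the results recalled above.

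Our starting point is the work of Gama--Mart\'in--M{\o}ller \cite{GMM} on translating solitons of mean curvature flow. They show that bounded exterior solutions of the graphical translator equation, of any size, decay like the Green's function of a drift Laplacian. Their argument first identifies the limit on the side from which the drift arrives. It carries this information across the domain by minimizing over a family of exponential barriers, and then improves the decay by an anisotropic bootstrap. Rigidity follows from a flux identity of Neves--Tian \cite{NT}. Up to the direction of the drift, their linear operator is the scalar Oseen operator, and we apply the same scheme to
\[
L=u\cdot\nabla-\Delta .
\]

Since the velocity has no maximum principle, we follow \cite{GW,Amick88} in working with the vorticity $\omega=\curl u$ and the head pressure $\Phi=p+\frac12|u|^2+\mathrm{const}$. They satisfy
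\begin{equation}\label{head}
L\Phi=-|\omega|^2 .
\end{equation}
In the plane, exponential barriers confine $\omega$ and $\Phi$ to a downstream sector, and a flux inequality for $\cosh(K\Phi)$ then bounds $\int\omega^2$.

In space, two further ingredients are needed. The first is an estimate for $L$ that keeps the parabolic gain for sources in divergence form, although $u-u_\infty$ is supercritical. It rests on an entropy computation going back to Nash \cite{Nash}. The second is an identity for the streamwise component of $\omega$, in which the leading vortex stretching terms cancel. Together they give a bootstrap that improves the decay of $\Phi$ outside the wake by a factor $|x|^{1/2-3a}$ at each step. This is the origin of the exponent $1/6$.

As a consequence, the known uniqueness theorems hold in larger classes.

\begin{thmC}
Let $\Omega\subset\R^n$ be a domain exterior to a bounded domain with smooth boundary. There is $c_0=c_0(\Omega)>0$ such that the following holds for $0<|u_\infty|<c_0$.
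\begin{enumerate}
\item If $n=2$, then \eqref{NS}--\eqref{BC} has exactly one solution $u$.
\item If $n=3$, then \eqref{NS}--\eqref{BC} has exactly one solution $u$ satisfying \eqref{rate} for some $a>1/6$.
\end{enumerate}
\end{thmC}

Section \ref{sec:plane} treats plane flows. In Section \ref{sec:boot} we show that three-dimensional vorticity decays rapidly outside the wake, and in Section \ref{sec:flux} we deduce that the energy flux is finite. Section \ref{sec:end} completes the proofs of the three theorems.

\section{Finite energy in the plane exterior problem}\label{sec:plane}

In Sections \ref{sec:plane}--\ref{sec:flux} we write $r=|x|$ and $\Omega=\{r>R_0\}$. We enlarge $R_0\geq1$ whenever convenient, so $(u,p)$ is smooth on $\overline\Omega$. Constants $C$ may depend on the solution. Since $\diverg u=0$, the formal adjoint of $L$ is $L^*=-u\cdot\nabla-\Delta$.

\begin{thm}\label{thm:plane}
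Let $n=2$, and suppose that $|u|\leq M$ and $u_1\geq c>0$ in $\Omega$. Then $\int_\Omega|\nabla u|^2<\infty$.
\end{thm}

We first record an interior estimate, which will be used in both dimensions.

\begin{lem}\label{lem:interior}
Let $0<\eps\leq1$, and let $\bar u$ be a constant vector with $|\bar u|\leq1$. If $u$ solves \eqref{NS} and $|u-\bar u|\leq M\eps$ in $B_{2/\eps^2}(x)$, then
\[
|\nabla^ku(x)|\leq C(k,M)\,\eps^{k+1},\qquad k\geq1 .
\]
\end{lem}

\begin{proof}
The field $V(y,t)=\eps^{-1}\bigl(u(x+\eps^{-1}y+\eps^{-2}t\bar u)-\bar u\bigr)$ solves the time-dependent Navier--Stokes equations in $B_1\times(-1,0]$, and $|V|\leq M$. Serrin's interior regularity argument \cite{Serrin} bounds all its spatial derivatives in a smaller cylinder in terms of $M$. Indeed, one alternates the interior $L^s$ estimates for the two equations
\[
(\partial_t-\Delta)\curl V=-\curl\diverg(V\otimes V),\qquad -\Delta V=\curl\curl V,
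\]
neither of which involves the pressure.
\end{proof}

For the rest of this section we assume the hypotheses of Theorem \ref{thm:plane}. By Lemma \ref{lem:interior} with $\bar u=0$ and $\eps=1$, all derivatives of $u$ are bounded. With $\omega=\partial_1u_2-\partial_2u_1$ and $(y_1,y_2)^\perp=(-y_2,y_1)$, equation \eqref{NS} gives
\begin{equation}\label{plane-eq}
L\omega=0,\qquad \nabla\Phi=\nabla^\perp\omega-\omega u^\perp .
\end{equation}
In particular $\nabla\Phi$ is bounded.

The next lemma is the analogue of the first decay estimate in \cite{GMM}. For solutions in the classical classes, exponential decay of the vorticity outside the wake is well known \cite{Clark,Amick91}.

\begin{lem}\label{lem:exp}
Let $\alpha=c/2$ and $\beta=c^2/(8M)$, and put $E(x)=e^{\alpha x_1-\beta|x_2|}$. For a suitable choice of the additive constant in $\Phi$,
\[
|\omega|+|\nabla\omega|+|\Phi|+|\nabla\Phi|\leq CE\quad\text{in }\Omega .
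\]
\end{lem}

\begin{proof}
We first show that $\omega\to0$, by an argument of Koch--Nadirashvili--Seregin--\v Sver\'ak \cite{KNSS}. Let $s=\limsup_{|x|\to\infty}|\omega|$. A suitable sequence of translates of $u$ converges smoothly on compact sets to a bounded solution on $\R^2$ whose vorticity has modulus at most $s$, with equality at the origin. By the strong maximum principle this vorticity is constant. Its integral over $B_R$ is $O(R)$ by Stokes' theorem, so $s=0$.

Now consider the family of exponents
\[
\Xi=\{\xi\in\R^2:\ u(x)\cdot\xi\geq|\xi|^2\text{ for all }x\in\Omega\}.
\]
For $\xi\in\Xi$ we have $Le^{\xi\cdot x}\geq0$. Also $|\xi|\leq M$, so $e^{\xi\cdot x}\geq e^{-MR_0}$ on $\partial\Omega$. Since $\omega\to0$, the maximum principle gives
\[
|\omega(x)|\leq C\inf_{\xi\in\Xi}e^{\xi\cdot x}.
\]
The vectors $\xi=(\alpha,\pm\beta)$ belong to $\Xi$, because $u\cdot\xi\geq3c^2/8$ and $|\xi|^2\leq c^2/4+c^2/64$. Hence $|\omega|\leq CE$. Interior estimates and \eqref{plane-eq} give $|\nabla\omega|+|\nabla\Phi|\leq CE$.

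It follows that $\Phi$ has a limit as $x_1\to-\infty$, independent of $x_2$. We normalize it to be zero. Integration along horizontal half-lines gives $|\Phi|\leq CE$ where $|x_2|>R_0$ or $x_1<-R_0$. In the remaining half-strip this bound follows from $|\Phi|\leq C(1+r)$.
\end{proof}

Thanks to this decay, we can use test functions that depend on $x_1$ alone. For these the transport term has a good sign.

\begin{lem}\label{lem:flux}
Let $w\geq0$ be smooth on $\overline\Omega$, with $w+|\nabla w|=O(\min\{1,E\})$. Suppose that $Lw\leq g-f$, where $f,g\geq0$ are continuous and $g$ is integrable. Then
\[
\int_\Omega f+\sup_{s\in\R}\int_{\Omega\cap\{|x_1-s|<1\}}w
\leq C(c,M)\Bigl(\int_\Omega g+\int_{\partial\Omega}(w+|\nabla w|)\Bigr).
\]
\end{lem}

\begin{proof}
Let $\eta(x_1)=(1+e^{\alpha(x_1-s)})^{-1}$. Then $-\alpha\eta\leq\eta'<0$ and $|\eta''|\leq\alpha|\eta'|$, so that
\[
L^*\eta\geq(c-\alpha)|\eta'|=\alpha|\eta'| .
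\]
Integrate the identity
\[
\eta Lw-wL^*\eta=\diverg(\eta wu-\eta\nabla w+w\nabla\eta)
\]
over $\Omega\cap B_R$. For fixed $s$, the function $\eta\min\{1,E\}$ decays exponentially in $r$, so the flux through $\partial B_R$ tends to zero. Therefore
\[
\int_\Omega\eta f+\alpha\int_\Omega|\eta'|w\leq\int_\Omega g+C(c,M)\int_{\partial\Omega}(w+|\nabla w|).
\]
Finally, $|\eta'|$ has a positive lower bound on $\{|x_1-s|<1\}$ that is independent of $s$, and $\eta\nearrow1$ as $s\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:plane}]
We apply Lemma \ref{lem:flux} three times. First, $L(\omega^2)=-2|\nabla\omega|^2$ gives
\begin{equation}\label{gradomega}
\int_\Omega|\nabla\omega|^2<\infty .
\end{equation}

Second, for $t>0$ the function $w=\sqrt{\omega^2+t^2}-t$ satisfies $Lw\leq0$, $w\leq|\omega|$ and $|\nabla w|\leq|\nabla\omega|$. Letting $t\to0$, we obtain
\begin{equation}\label{strips}
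\sup_s\int_{\Omega\cap\{|x_1-s|<1\}}|\omega|<\infty .
\end{equation}
This implies that $\Phi$ is bounded. To see this, fix $\zeta\in C_c^\infty(-1,1)$ with $\int\zeta=1$, and let $y$ be a distant point, say with $y_2\geq0$. By \eqref{plane-eq} we have $\partial_2\Phi=\partial_1\omega-\omega u_1$. Since $\Phi\to0$ as $x_2\to\infty$,
\[
\int\zeta(x_1-y_1)\Phi(x_1,y_2)\,dx_1
=\int_{\{x_2>y_2\}}\bigl(\zeta'(x_1-y_1)+u_1\zeta(x_1-y_1)\bigr)\,\omega\,dx .
\]
The right side is bounded by \eqref{strips}, and the left side differs from $\Phi(y)$ by at most $C\sup|\nabla\Phi|$. The case $y_2<0$ is symmetric.

Third, let $K=4/c^2$ and $w=\cosh(K\Phi)-1$. From \eqref{plane-eq} we have $c^2\omega^2\leq2|\nabla\Phi|^2+2|\nabla\omega|^2$, that is, $K|\nabla\Phi|^2\geq2\omega^2-K|\nabla\omega|^2$. By \eqref{head} and the boundedness of $\Phi$,
\[
Lw\leq K\cosh(K\Phi)\bigl(\omega^2-K|\nabla\Phi|^2\bigr)\leq-K\omega^2+C|\nabla\omega|^2 .
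\]
Moreover $w+|\nabla w|\leq C|\Phi|\leq C\min\{1,E\}$. Lemma \ref{lem:flux} and \eqref{gradomega} give $\int_\Omega\omega^2<\infty$.

To finish, choose $\chi_R\in C_c^\infty(\Omega;[0,1])$ equal to $1$ on $\{2R_0<r<R\}$, with $\int|\nabla\chi_R|^2$ bounded independently of $R$. Then
\[
\int|\nabla(\chi_Ru)|^2=\int|\curl(\chi_Ru)|^2+|\diverg(\chi_Ru)|^2\leq2\int_\Omega\omega^2+CM^2,
\]
and we let $R\to\infty$.
\end{proof}

\section{Anisotropic decay bootstrapping in three dimensions}\label{sec:boot}

In this section and the next, $u$ is as in Theorem (II). After rotating, rescaling, decreasing $a$ and enlarging $R_0$, we may assume that
\begin{equation}\label{setup}
u=\ee_1+v,\qquad |v|\leq\min\{\tfrac12,\,Cr^{-a}\},\qquad \tfrac16<a<\tfrac14 .
\end{equation}
Lemma \ref{lem:interior}, with $\bar u=\ee_1$ and $\eps=r^{-a}$, gives
\begin{equation}\label{derivs}
|\nabla^kv|\leq C_kr^{-(k+1)a},\qquad k\geq0 .
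\end{equation}

Fix a smooth cutoff $\chi\geq0$ that vanishes near $\overline{B_{R_0}}$ and equals $1$ near infinity, and put $\tv=\chi v$. We claim that, after adding a constant to $p$,
\begin{equation}\label{pressure}
p=\partial_i\partial_j(-\Delta)^{-1}(\tv_i\tv_j)+O(r^{-2}).
\end{equation}
Both $\diverg\tv$ and $\partial_1\tv-\Delta\tv+\diverg(\tv\otimes\tv)+\nabla(\chi p)$ have compact support. Taking the divergence of the latter gives
\[
-\Delta(\chi p)=\partial_i\partial_j(\tv_i\tv_j)+\diverg f_0,\qquad f_0\in C_c^\infty .
\]
Thus $\chi p$ is the sum of the singular integral in \eqref{pressure}, the term $(-\Delta)^{-1}\diverg f_0=O(r^{-2})$, and an entire harmonic function. By \eqref{derivs} and \eqref{NS}, we have $\tv\otimes\tv\in W^{1,9}$ and $\nabla(\chi p)\in L^9$. So the harmonic function has gradient in $L^9$ and is constant, which proves \eqref{pressure}.

Splitting the singular integral at distances $1$ and $r/2$ from $x$, and using \eqref{derivs}, we get $p=O(r^{-2a}\log r)$. We fix the normalization
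\[
\Phi=p+\tfrac12(|u|^2-1)=O(r^{-a}).
\]

The Green's function of $\partial_1-\Delta$ has the exponential factor $e^{-\tau/2}$, where
\[
\tau=r-x_1 .
\]
For $0<\kappa<a$ we consider the regions
\[
U_\kappa=\{x\in\Omega:\ \tau>r^{1-\kappa}\}.
\]
They omit a thin neighborhood of the positive $x_1$-axis, and they shrink as $\kappa$ decreases. The goal of this section is the following.

\begin{thm}[Decay outside the wake]\label{thm:outside}
For every $N$ there are $\kappa>0$ and $C$ such that $|\omega|+|\Phi|\leq Cr^{-N}$ in $U_\kappa$.
\end{thm}

\subsection{Barriers and weights}

In place of exponentials we use a family of barriers built from $\tau$.

\begin{lem}\label{lem:barrier}
Let $m>|k|$ and $w=\tau^{-m}r^k$. Then $Lw\geq\frac{m-|k|}{2r}\,w$ in $U_\kappa$ for large $r$.
\end{lem}

\begin{proof}
With $\ell=\log w$ we have
\[
Lw/w=\partial_1\ell+v\cdot\nabla\ell-\Delta\ell-|\nabla\ell|^2 .
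\]
Now $\partial_1\tau=-\tau/r$, $|\nabla\tau|^2=2\tau/r$ and $\Delta\tau=2/r$. Hence $\partial_1\ell\geq(m-|k|)/r$, and in $U_\kappa$
\[
|\nabla\ell|^2+|\Delta\ell|\leq\frac{C}{\tau r}\leq Cr^{\kappa-2},\qquad |v\cdot\nabla\ell|\leq Cr^{-1-a+\kappa/2}.
\]
Both bounds are $o(1/r)$.
\end{proof}

We will measure source terms by averaging them against weights that approximately follow the flow. Let $A_R=\{R/4<r<4R\}$.

\begin{dfn}
The class $\mathcal W(\kappa,R)$ consists of the functions $\rho=\varphi^2$, with $\varphi\in C_c^\infty(A_R\cap U_\kappa)$, such that
\[
\int|L^*\rho|+4\int|\nabla\varphi|^2+\frac1R\int\rho\leq1 .
\]
Given $\kappa$, $R$ and $\rho\in\mathcal W(\kappa,R)$, we write
\[
\|f\|_\infty=\sup_{A_R\cap U_\kappa}|f|,\qquad \|f\|_s=\Bigl(\int|f|^s\rho\Bigr)^{1/s}\quad(s=1,2).
\]
For a quantity $X$ depending on $(\kappa,R,\rho)$, the notation $X\preceq R^{-b}$ means the following: for every $\vartheta>0$ and every sufficiently small $\kappa>0$, we have $X\leq R^{-b+\vartheta}$ for all large $R$ and all $\rho\in\mathcal W(\kappa,R)$.
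\end{dfn}

The relation $\preceq$ ignores constants and logarithms, and finitely many such relations may be added or multiplied. Note that $\mathcal W(\kappa,R)$ shrinks as $\kappa$ decreases. Integration by parts and the Cauchy--Schwarz inequality give
\begin{equation}\label{rules}
\Bigl|\int(Lf)\rho\Bigr|\leq\|f\|_\infty,\qquad
\Bigl|\int(\diverg h)\rho\Bigr|\leq\int|h||\nabla\rho|\leq\|h\|_2,\qquad
\|1\|_2\leq\sqrt R .
\end{equation}
The next lemma is a converse to the first of these inequalities.

\begin{lem}\label{lem:transport}
Let $F$ be smooth and bounded, with $\bigl|\int F\rho\bigr|\preceq R^{-b}$ for some $b>0$. Suppose that $f$ is smooth, that $Lf\leq F$ in $\Omega$, and that $f\to0$ at infinity. Then $\|\max\{f,0\}\|_\infty\preceq R^{-b}$.
\end{lem}

\begin{proof}
Fix $0<\vartheta<b/4$. Take $\kappa\leq\vartheta$ so small that $|\int F\rho|\leq R^{-b+\vartheta}$ for large $R$ and $\rho\in\mathcal W(\kappa,R)$. Put $\beta=b-3\vartheta>0$.

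For large $j$ and $R=2^j$, choose smooth functions $0\leq\varphi_j\leq1$, supported in $U_\kappa\cap\{R/2\leq r\leq2R\}$, such that $\sum\varphi_j^2=1$ in $U_{\kappa/2}$ for large $r$ and
\[
|\nabla^k\varphi_j|\leq CR^{-k(1-\kappa)},\qquad k=1,2 .
\]
For example, multiply a radial dyadic partition by a function of $\tau/r^{1-\kappa}$ that vanishes below $2$ and equals $1$ above $3$. Then $|L(\varphi_j^2)|+|L^*(\varphi_j^2)|\leq CR^{\kappa-1}$. Let $z_j$ solve
\[
Lz_j=\varphi_j^2F\ \text{ in }A_R,\qquad z_j=0\ \text{ on }\partial A_R .
\]

\smallskip\noindent\underline{Claim:}
\begin{equation}\label{claim}
|z_j(y)|\leq CR^{-\beta}\qquad\text{for }R/3\leq|y|\leq3R .
\end{equation}

Since $u_1\geq\frac12$, comparison with $2(4R\pm x_1)$ shows that the Dirichlet solution operators of $L$ and $L^*$ on $A_R$ have norm at most $16R$ on $L^\infty$. In particular $|z_j|\leq CR$, and interior estimates give $|\nabla z_j|\leq CR$ in $B_1(y)$.

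Let $g$ be smooth and supported in the ball of radius $R^{-b-1}$ about $y$, with $\int g=1$ and $0\leq g\leq CR^{3b+3}$. Let $G$ solve $L^*G=g$ in $A_R$, with $G=0$ on $\partial A_R$. Then $0<G\leq CR^{3b+4}$, and $\int G\leq16R$ by duality. Moreover,
\begin{equation}\label{duality}
z_j(y)=\int z_jg+O(R^{-b})=\int F\varphi_j^2G+O(R^{-b}).
\end{equation}

We now show that a multiple of $\varphi_j^2G$ is an admissible weight. Considering separately the sets where $G\geq R^{-6}$ and $G<R^{-6}$, we find $G|\log G|\leq CG\log R+R^{-3}$. Hence $\int G|\log G|\leq CR\log R$. Test the identity
\[
L^*(G\log G)=(1+\log G)g-|\nabla G|^2/G
\]
with $\varphi_j^2$. This gives
\[
\int\varphi_j^2\frac{|\nabla G|^2}{G}
=\int\varphi_j^2(1+\log G)g-\int G\log G\;L(\varphi_j^2)\leq CR^\kappa\log R .
\]
We also have $\int G|\nabla\varphi_j|^2\leq CR^{2\kappa-1}\leq C$ and
\[
L^*(\varphi_j^2G)=\varphi_j^2g+GL^*(\varphi_j^2)-4\varphi_j\nabla\varphi_j\cdot\nabla G .
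\]
Therefore
\[
\int|L^*(\varphi_j^2G)|+4\int|\nabla(\varphi_j\sqrt G)|^2+\frac1R\int\varphi_j^2G\leq CR^\kappa\log R .
\]
So $R^{-2\kappa}\varphi_j^2G\in\mathcal W(\kappa,R)$ for large $R$, and \eqref{claim} follows from \eqref{duality}.

\smallskip
Next, let $\zeta_j$ be rescalings of a fixed radial cutoff, equal to $1$ on $\{2R/5\leq r\leq5R/2\}$ and supported in $\{3R/8<r<8R/3\}$. Within unit distance of the support of $\nabla\zeta_j$ we have $Lz_j=0$, so $|\nabla z_j|\leq CR^{-\beta}$ on that support. Hence $z=\sum\zeta_jz_j$ satisfies
\[
z=O(r^{-\beta}),\qquad Lz=\sum\varphi_j^2F+O(r^{-\beta-1}).
\]
Thus, for large $R_1$, we have $L(f-z)\leq Cr^{-\beta-1}$ in $U_{\kappa/2}\cap\{r>R_1\}$, and $f-z\to0$ at infinity. On this set consider
\[
w=\tau^{-\beta}+\bigl(r^{1-\kappa/2}/\tau\bigr)^{4\beta/\kappa}.
\]
By Lemma \ref{lem:barrier} and $\tau\leq2r$, we have $Lw\geq C^{-1}r^{-\beta-1}$. On the boundary of the set, $w$ has a positive lower bound. The maximum principle gives $f-z\leq Cw$. Consequently $f\leq Cr^{-\beta(1-\kappa/4)}$ in $U_{\kappa/4}$. As $\vartheta$ is arbitrary and $\kappa\leq\vartheta$, the lemma follows.
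\end{proof}

\subsection{The streamwise vorticity}

We split the vorticity into its components along and across the flow, as is customary in the theory of secondary flows \cite{Hawthorne}:
\[
\omega=\lambda u+\sigma,\qquad \lambda=W\cdot\omega,\qquad W=u/q,\qquad q=|u|^2 .
\]
Thus $\sigma\cdot u=0$ and $\frac14\leq q\leq\frac94$. Equation \eqref{NS} can be written as $\nabla\Phi-u\times\omega=\Delta u=-\curl\omega$. Since $u\times\omega=u\times\sigma$, it follows that
\begin{equation}\label{sigma}
\sigma=(\nabla\Phi+\curl\omega)\times W,\qquad \sigma\cdot\Delta u=\sigma\cdot\nabla\Phi .
\end{equation}
The first formula controls $\sigma$. The next lemma provides the equation for $\lambda$.

\begin{lem}\label{lem:lambda}
We have $(1+2\Phi)L\lambda=g+\diverg h$, where $g$ and $h$ are smooth and
\begin{align*}
|g|&\leq C\bigl(|\nabla\lambda|(|\nabla u|+|\nabla p|)+|\lambda||\nabla u|^2+|\nabla u||\omega||\nabla\Phi|\bigr),\\
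|h|&\leq C\bigl(|\lambda||\nabla u|+|p||\nabla\lambda|+(|p|+|\nabla u|)|\sigma|+|\omega||\nabla\Phi|\bigr).
\end{align*}
\end{lem}

\begin{proof}
In the vorticity equation $L\omega=(\omega\cdot\nabla)u$, the terms $\lambda(u\cdot\nabla)u$ cancel, leaving
\[
(u\cdot\nabla\lambda)u+(u\cdot\nabla)\sigma-(\sigma\cdot\nabla)u=\Delta\omega .
\]
Take the scalar product with $u$. From $u\cdot\sigma=0$ and $(u\cdot\nabla)u=\frac12\nabla q-u\times\sigma$ we get $u\cdot(u\cdot\nabla)\sigma=-\frac12\sigma\cdot\nabla q$. Hence
\[
q\,u\cdot\nabla\lambda-\sigma\cdot\nabla q=u\cdot\Delta\omega .
\]
Using $\Delta(u\cdot\sigma)=0$, we also have
\[
u\cdot\Delta\omega=q\Delta\lambda+\nabla\lambda\cdot\nabla q+\lambda\,u\cdot\Delta u+\sigma\cdot\Delta u-2\partial_k(\sigma\cdot\partial_ku).
\]
By \eqref{sigma} and $\nabla q=2\nabla\Phi-2\nabla p$, these two identities combine to
\begin{equation}\label{qL}
qL\lambda=\nabla\lambda\cdot\nabla q-2\partial_k(\sigma\cdot\partial_ku)+\lambda\,u\cdot\Delta u-2\sigma\cdot\nabla p+3\sigma\cdot\nabla\Phi .
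\end{equation}

The first two terms on the right already have the required form. So does the third, because
\[
\lambda\,u\cdot\Delta u=\tfrac12\diverg(\lambda\nabla q)-\tfrac12\nabla\lambda\cdot\nabla q-\lambda|\nabla u|^2 .
\]
For the fourth, $\diverg\omega=0$ gives $\diverg\sigma=-u\cdot\nabla\lambda=-L\lambda-\Delta\lambda$, so that
\[
\sigma\cdot\nabla p=pL\lambda+\diverg(p\sigma+p\nabla\lambda)-\nabla p\cdot\nabla\lambda .
\]
Moving $-2pL\lambda$ to the left of \eqref{qL} produces the coefficient $q+2p=1+2\Phi$. For the last term, \eqref{sigma} gives
\begin{align*}
\sigma\cdot\nabla\Phi&=(\curl\omega\times W)\cdot\nabla\Phi
=W_k(\partial_k\omega_j-\partial_j\omega_k)\partial_j\Phi\\
&=\diverg\bigl((\omega\cdot\nabla\Phi)W-(W\cdot\nabla\Phi)\omega\bigr)-\nabla\lambda\cdot\nabla\Phi+O(|\nabla W||\omega||\nabla\Phi|).
\end{align*}
Here the second derivatives of $\Phi$ in the divergence cancel, and we used $\diverg\omega=0$ and $W_k\partial_j\omega_k=\partial_j\lambda-\omega_k\partial_jW_k$. The lemma follows, since $|\nabla W|+|\nabla q|\leq C|\nabla u|$ and $|\nabla\Phi|\leq C(|\nabla u|+|\nabla p|)$.
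\end{proof}

\subsection{The bootstrap}

Put
\[
\eps=R^{-a},\qquad \gamma=3a-\tfrac12\in(0,a).
\]
The estimates at the beginning of this section give
\begin{equation}\label{start}
\|v\|_\infty+\|\Phi\|_\infty\preceq\eps,\qquad \|\nabla u\|_\infty+\|p\|_\infty\preceq\eps^2 .
\end{equation}

\begin{prop}\label{prop:boot}
Suppose that $\|\Phi\|_\infty\preceq\delta$, where $\delta=R^{-d}$ and $d\geq a$. Then
\[
\|\omega\|_\infty\preceq\eps\sqrt\delta,\qquad \|\Phi\|_\infty\preceq R^{-\gamma}\delta .
\]
\end{prop}

\begin{proof}
\emph{Step 1: energy estimates.} Applying \eqref{rules} to \eqref{head} and to $L(\Phi^2)=-2\Phi|\omega|^2-2|\nabla\Phi|^2$, we get
\begin{equation}\label{e1}
\|\omega\|_2^2\preceq\delta,\qquad \|\nabla\Phi\|_2\preceq\delta .
\end{equation}
Next, $L|\omega|^2=F-2|\nabla\omega|^2$ with $F=2\omega\cdot(\omega\cdot\nabla)u$, and $\|F\|_1\preceq\eps^2\delta$. Lemma \ref{lem:transport} bounds $|\omega|^2$, and then \eqref{rules} bounds $\nabla\omega$:
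\begin{equation}\label{e2}
\|\omega\|_\infty^2\preceq\eps^2\delta,\qquad \|\nabla\omega\|_2^2\preceq\eps^2\delta .
\end{equation}
By \eqref{sigma}, it follows that
\begin{equation}\label{e3}
\|\sigma\|_2\preceq S:=\max\{\delta,\eps\sqrt\delta\}.
\end{equation}
The identity $|\nabla u|^2=|\omega|^2+\diverg((v\cdot\nabla)v)$ and \eqref{rules} give
\[
\|\nabla u\|_2^2\leq\|\omega\|_2^2+\|v\|_\infty\|\nabla u\|_2 .
\]
Since $\delta\leq\eps$ and $\nabla p=\nabla\Phi-\frac12\nabla q$, we conclude that
\begin{equation}\label{e4}
\|\nabla u\|_2+\|\nabla p\|_2\preceq\sqrt\eps .
\end{equation}

\emph{Step 2: the streamwise component.} We claim that
\begin{equation}\label{e5}
\|\lambda\|_\infty+\|\nabla\lambda\|_2\preceq\eps^2S .
\end{equation}
Suppose that $\|\lambda\|_\infty+\|\nabla\lambda\|_2\preceq\Lambda$, where $\Lambda\leq1$ is a power of $R$. By \eqref{e1} and \eqref{e2}, this holds for $\Lambda=1$. Put $\Lambda'=\max\{\sqrt\eps\,\Lambda,\eps^2S\}$. Inserting \eqref{start}--\eqref{e4} into Lemma \ref{lem:lambda}, term by term, gives
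\begin{align*}
\|g\|_1&\preceq\max\{\sqrt\eps\,\Lambda,\ \eps\Lambda,\ \eps^2\delta^{3/2}\}\leq\Lambda',\\
\|h\|_2&\preceq\max\{\sqrt\eps\,\Lambda,\ \eps^2\Lambda,\ \eps^2S,\ \eps^2\delta\}\leq\Lambda' .
\end{align*}
For large $r$ we may divide by $1+2\Phi$. Then $L\lambda=g'+\diverg h'$, where
\[
g'=\frac{g}{1+2\Phi}+\frac{2h\cdot\nabla\Phi}{(1+2\Phi)^2},\qquad h'=\frac{h}{1+2\Phi},
\]
and $\|g'\|_1+\|h'\|_2\preceq\Lambda'$ by \eqref{e1}. Thus $|\int(L\lambda)\rho|\preceq\Lambda'$. Lemma \ref{lem:transport}, with $f=\pm\lambda$ and $F=\pm L\lambda$, gives $\|\lambda\|_\infty\preceq\Lambda'$. Moreover, the identity $|\nabla\lambda|^2=\lambda L\lambda-\frac12L(\lambda^2)$ and \eqref{rules} give
\[
\|\nabla\lambda\|_2^2\leq\|\lambda\|_\infty\bigl(\|g'\|_1+\|h'\|_2+\|\lambda\|_\infty\bigr)+\|\nabla\lambda\|_2\|h'\|_2 ,
\]
so that $\|\nabla\lambda\|_2\preceq\Lambda'$. We may therefore replace $\Lambda$ by $\Lambda'$. After finitely many repetitions we reach \eqref{e5}.

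\smallskip
\emph{Step 3: the gain.} We show that
\begin{equation}\label{e6}
\|\omega\|_2^2\preceq R^{-\gamma}\delta .
\end{equation}
We have $|\omega|^2=q\lambda^2+|\sigma|^2$ and $S^2\leq\eps\delta\leq R^{-\gamma}\delta$. So it remains to estimate $\int q\lambda^2\rho$.

If $d\geq2a$, then $S=\eps\sqrt\delta$. By \eqref{e5} and $\int\rho\leq R$,
\[
\int q\lambda^2\rho\preceq R\eps^6\delta=R^{-2\gamma}\delta .
\]

If $d<2a$, then $S=\delta$. In this case we use $q\lambda=u\cdot\curl v$ and integrate by parts:
\[
\int q\lambda^2\rho=\int v\cdot\curl(\rho\lambda u)
=\int v\cdot\bigl(\rho\,\nabla\lambda\times u+\lambda\,\nabla\rho\times u+\rho\lambda\omega\bigr).
\]
By \eqref{rules}, \eqref{e1} and \eqref{e5}, the right side is at most
\[
C\|v\|_\infty\bigl(\sqrt R\,\|\nabla\lambda\|_2+\sqrt R\,\|\lambda\|_\infty+\|\omega\|_2^2\bigr)
\preceq\max\{\sqrt R\,\eps^3,\eps\}\,\delta=R^{-\gamma}\delta .
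\]
This proves \eqref{e6}. Lemma \ref{lem:transport}, with $f=\pm\Phi$ and $F=\mp|\omega|^2$, now gives $\|\Phi\|_\infty\preceq R^{-\gamma}\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:outside}]
By \eqref{start}, Proposition \ref{prop:boot} applies with $d=a$. By induction it applies with $d=a+k\gamma$ for every $k\in\mathbb N$. It suffices to take $d>2N$.
\end{proof}

\section{The energy flux in three dimensions}\label{sec:flux}

We now pass from decay outside the wake to a global energy bound.

\begin{thm}\label{thm:space}
Under the assumption \eqref{setup}, we have $\int_\Omega|\nabla u|^2<\infty$. If $(u,p)$ is a smooth solution on all of $\R^3$, then $u\equiv\ee_1$.
\end{thm}

By Theorem \ref{thm:outside}, we can fix $\kappa\in(0,a)$ such that $|\omega|\leq Cr^{-7}$ in $U_\kappa$. Write $x=(x_1,x')$, and let $\mathcal C=\{|x'|<x_1\}$ be the downstream cone. For $0\leq\mu\leq2-2a$, consider the growth condition
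\begin{equation}\label{growth}
\int_{B_R}|\tv|^2\leq CR^{1+\mu}\qquad\text{for all }R\geq1 .
\end{equation}
It holds for $\mu=2-2a$ by \eqref{setup}. The next lemma shows that only a small part of this energy lies outside the cone.

\begin{lem}\label{lem:cone}
If \eqref{growth} holds, then for large $R$
\[
\int_{A_R\setminus\mathcal C}|v|^2\leq CR^{1+\mu-\kappa},\qquad \int_{A_R}p^2\leq CR^{1+\mu-2a}.
\]
\end{lem}

\begin{proof}
We first write $\tv$ as the sum of a gradient and a field concentrated near the wake. Let
\[
Z(x)=\int_{-\infty}^{x_1}(\curl\tv)(s,x')\times\ee_1\,ds .
\]
Interior estimates for the vorticity equation give $|\nabla\omega|\leq Cr^{-7}$ in $\{x_1<0\}$, so we may differentiate under the integral. Since $\curl\tv$ is divergence free, we obtain $\curl Z=\curl\tv$. Hence $\tv-Z=\nabla\psi$ on $\R^3$ for some function $\psi$.

Both $\tau$ and $\tau/r^{1-\kappa}$ increase in the direction $-\ee_1$. So for a distant point $x\in U_\kappa$, the ray of integration stays in $U_\kappa$, at distance at least $\tau(x)/2$ from the origin. Therefore
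\[
|Z|\leq C\tau^{-6}\leq Cr^{-3}\qquad\text{in }U_\kappa .
\]

Put $\ell(x_1)=2x_1^{1-\kappa/2}$. Since $|x'|^2=\tau(r+x_1)$, every distant point outside $U_\kappa$ satisfies $x_1>0$ and $|x'|<\ell(x_1)$. Let $\bar\psi(x_1)$ be the mean of $\psi(x_1,\cdot)$ over the annulus $D=\{\ell<|x'|<2\ell\}$. Let $\zeta$ be a smooth function that vanishes for $x_1\leq1$ and for $|x'|\geq2\ell$, and equals $\zeta_0(|x'|/\ell)$ for $x_1\geq2$, where $\zeta_0=1$ on $[0,1]$ and $\zeta_0=0$ on $[2,\infty)$. Define
\[
Y=\tv-\nabla\bigl(\psi-\zeta(\psi-\bar\psi)\bigr)
=(1-\zeta)Z+\zeta(\tv-\bar\psi'\ee_1)+(\psi-\bar\psi)\nabla\zeta .
\]
For large $x_1$, the gradient of $\zeta$ is supported in $\overline D$, where $|\nabla\zeta|\leq C/\ell$ and $|\nabla\psi|\leq|v|+Cr^{-3}$. Since $\ell'$ is bounded, $|\bar\psi'|$ is at most a constant times the mean of $|\nabla\psi|$ over $D$. It follows that $Y=O(r^{-a})$. By Poincar\'e's inequality on $D$, we also get
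\[
\int_{|x'|<2\ell}|Y|\,dx'\leq C\int_{|x'|<2\ell}(|v|+r^{-3})\,dx' .
\]
Outside the set $\{x_1>0,\ |x'|<2\ell\}$ we have $Y=Z=O(r^{-3})$. This set meets $A_R$ in volume $O(R^{3-\kappa})$. The Cauchy--Schwarz inequality and \eqref{growth} therefore give
\begin{equation}\label{L1}
\int_{R<r<2R}|Y|\leq CR^{2+(\mu-\kappa)/2},\qquad R\geq1 .
\end{equation}

Let $\mathbb P$ be the Leray projection on $\R^3$. It is bounded on $L^s$ for $1<s<\infty$, and its kernel is $O(|x|^{-3})$ away from the origin. The fields $\tv$ and $Y$ lie in $L^{18}$ and differ by a gradient. Hence
\[
\tv=\mathbb PY+\nabla\Delta^{-1}\diverg\tv ,
\]
and the last term lies in $L^2$. Write $Y=Y_1+Y_2$, where $Y_1$ is the restriction of $Y$ to $\{2|x'|<x_1,\ r>1\}$. Then $Y_2\in L^2$, so $\mathbb PY_2\in L^2$. For $x\notin\mathcal C$ and $y$ in the support of $Y_1$, we have $|x-y|\geq C^{-1}\max\{|x|,|y|\}$. Since $0<2+(\mu-\kappa)/2<3$, estimate \eqref{L1} gives
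\[
|\mathbb PY_1(x)|\leq C\sum_{j\geq0}\frac{2^{j(2+(\mu-\kappa)/2)}}{\max\{|x|,2^j\}^3}\leq C|x|^{-1+(\mu-\kappa)/2}.
\]
This proves the first assertion.

For the pressure we use \eqref{pressure}. By the $L^2$ boundedness of singular integrals, the part of $\tv\otimes\tv$ in $\{R/8<r<8R\}$ contributes at most $CR^{(1+\mu)/2-a}$ to $\|p\|_{L^2(A_R)}$. By \eqref{growth} and $\mu<2$, all remaining contributions are $O(R^{\mu-2})$ pointwise on $A_R$. Their $L^2$ norm is $O(R^{\mu-1/2})$, which suffices because $\mu\leq2-2a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:space}]
Let $\eta=\eta_0(r/R)$, where $\eta_0$ is smooth and nonincreasing, equals $1$ on $[0,\frac12]$, vanishes on $[3,\infty)$, and has $\eta_0'<0$ on $[1,2]$. Test the local energy identity
\[
|\nabla v|^2+\tfrac12L|v|^2+\diverg(pv)=0
\]
with $\chi\eta$. For large $R$ this gives
\begin{equation}\label{energy}
\int\chi\eta|\nabla v|^2-\frac12\int|v|^2\partial_1\eta
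=C_0+\int\bigl(p+\tfrac12|v|^2\bigr)v\cdot\nabla\eta+\frac12\int|v|^2\Delta\eta ,
\end{equation}
where $C_0$ collects the terms containing derivatives of $\chi$ and does not depend on $R$.

Assume \eqref{growth}. By \eqref{setup} and Lemma \ref{lem:cone}, the two integrals on the right are $O(R^{\mu-a})$, and the part of $\int|v|^2\partial_1\eta$ outside $\mathcal C$ is $O(R^{\mu-\kappa})$. Inside $\mathcal C$ we have $-\partial_1\eta\geq0$, and $-\partial_1\eta\geq(CR)^{-1}$ when $R<r<2R$. Using Lemma \ref{lem:cone} once more, we obtain
\begin{equation}\label{final}
\int\chi\eta|\nabla v|^2+\frac1{CR}\int_{R<r<2R}|v|^2\leq C_0+CR^{\mu-\kappa}.
\end{equation}
Summing over dyadic annuli shows that \eqref{growth} holds with $\max\{\mu-\kappa,0\}$ in place of $\mu$. After finitely many steps it holds with $\mu=0$. Letting $R\to\infty$ in \eqref{final} then gives $\int\chi|\nabla v|^2\leq C_0$.

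If the solution is entire, we may test with $\eta$ instead of $\chi\eta$ in \eqref{energy}. The constant $C_0$ then disappears, and the same estimate gives $\int_{\R^3}|\nabla v|^2=0$.
\end{proof}

\section{Wake asymptotics and uniqueness}\label{sec:end}

It remains to combine the energy bounds with the following known facts about $D$-solutions.

\begin{prop}\label{prop:known}
\leavevmode
\begin{enumerate}
\item[(a)] A $D$-solution of \eqref{NS} in a plane exterior domain converges uniformly to a constant $u_\infty$ \cite{KPR}. If $u_\infty\neq0$, then $u-u_\infty=O(|x|^{-1/2})$ \cite{Sazonov,Smith}; see also \cite[Chapter XII]{Galdi}.
\item[(b)] A $D$-solution of \eqref{NS} in an exterior domain of $\R^3$ that tends to $u_\infty\neq0$ satisfies $u-u_\infty=O(|x|^{-1})$ \cite{Babenko}; see also \cite[Chapter X]{Galdi}.
\item[(c)] Let $\Omega$ be as in Theorem (III). If $|u_\infty|>0$ is sufficiently small, depending on $\Omega$, then \eqref{NS}--\eqref{BC} has exactly one $D$-solution. See \cite{FS,KR} for $n=2$, and \cite[Chapter X]{Galdi} for $n=3$.
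\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorems (I), (II) and (III)]
For Theorem (I), rotate $\ee$ to $\ee_1$. Theorem \ref{thm:plane} shows that $u$ is a $D$-solution. By Proposition \ref{prop:known}(a) it has a limit, which is nonzero because $u_1\geq c$, and the stated rate follows. A solution with a nonzero limit $u_\infty$ satisfies the hypotheses near infinity with $\ee=u_\infty/|u_\infty|$.

Theorem (II) follows from Theorem \ref{thm:space} and Proposition \ref{prop:known}(b).

Finally, by Theorems (I) and (II), every solution considered in Theorem (III) is a $D$-solution. Conversely, the $D$-solution in Proposition \ref{prop:known}(c) is one of them, by part (b) when $n=3$. Theorem (III) therefore follows from Proposition \ref{prop:known}(c).
\end{proof}

\end{document}
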